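\documentclass[runningheads]{llncs}
\usepackage{amsmath,amssymb,booktabs,tikz}
\newcommand{\df}[1]{\emph{#1}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\rev}[1]{\overline{#1}}
\newtheorem{open}{Open Problem}

\begin{document}

\title{Upward Planar DAGs and Planar Posets\\ Have Unbounded Stack Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Upward Planar DAGs Have Unbounded Stack Number}
\institute{}
\maketitle

\begin{abstract}
The stack number (page number) of a directed acyclic graph (DAG) is the least
number of crossing-free sets into which its edges can be split when the vertices
are placed on a line in a topological order.

We prove that the stack number of upward planar DAGs is unbounded. It can be
$\Omega(\log n/\log\log n)$ for $n$-vertex graphs of treewidth $3$, whereas the
best previous lower bound for any upward planar DAG was $5$. The same bound holds
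for planar posets, which answers a question of Nowakowski and Parker from 1989.
On the positive side, chordal upward planar DAGs, and in particular upward planar
$2$-trees, have constant stack number.
\end{abstract}

\section{Introduction}

A \df{vertex order} of a DAG is a total order $<$ of its vertices in which the tail
of every edge precedes its head. Edges $(s,t)$ and $(s',t')$ \df{cross} if
$s<s'<t<t'$, and a \df{stack} is a set of edges no two of which cross. The
\df{stack number} of the DAG is the least number of stacks that cover its edges,
taken over all vertex orders.

Planar DAGs may need linearly many stacks~\cite{HPT99}, so attention has focused on
\df{upward planar} DAGs. These have a crossing-free drawing in which every edge
rises strictly from its tail to its head. A poset is \df{planar} if its diagram,
the DAG of its cover relations, is upward planar. The following question goes back
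to Nowakowski and Parker~\cite{NP89} for posets and to Heath, Pemmaraju, and
Trenk~\cite{HPT99} for DAGs. Its DAG version is Open Problem~1 of N\"ollenburg and
Pupyrev~\cite{NP23}.

\begin{open}\label{open:main}
Does some fixed number of stacks suffice for all upward planar DAGs, or at least
for all planar posets?
\end{open}

The answer is positive for several classes. Frati, Fulek, and
Ruiz-Vargas~\cite{FFR13} proved it for upward planar $3$-trees, and N\"ollenburg and
Pupyrev~\cite{NP23} showed that these graphs have a vertex order with at most five
mutually crossing edges. The latter authors also treated three families of
outerplanar DAGs. Building on their work, Jungeblut, Merker, and
Ueckerdt~\cite{JMU25} showed that $24776$ stacks suffice for every outerplanar DAG.
For general upward planar DAGs with $n$ vertices, the best lower bound so far was
$5$~\cite{JMU22,NP23}, and the best upper bound is
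$\Oh((n\log n)^{2/3})$~\cite{JMU22}.

\paragraph{Our Contributions.}
We answer both parts of Open Problem~\ref{open:main} in the negative. A
\df{$k$-twist} is a set of $k$ mutually crossing edges; it requires $k$ stacks.
Section~\ref{sect:p3t} contains the main construction.

\begin{theorem}\label{thm:dag}
For every $k\ge 2$ there is an upward planar DAG of treewidth at most~$3$ with
$k^{\Oh(k)}$ vertices in which every vertex order has a $k$-twist. Hence there are
$n$-vertex upward planar partial $3$-trees with stack number
$\Omega(\log n/\log\log n)$.
\end{theorem}

Thus the constant bound for upward planar $3$-trees~\cite{FFR13,NP23} does not
extend to upward planar partial $3$-trees. The graphs of Theorem~\ref{thm:dag} have
many transitive edges, which we remove in Section~\ref{sect:poset}.

\begin{theorem}\label{thm:poset}
For every $k\ge 2$ there is a planar poset with $k^{\Oh(k)}$ elements whose diagram
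has treewidth at most $4$ and has a $k$-twist in every vertex order. Hence there
are $n$-element planar posets with stack number $\Omega(\log n/\log\log n)$.
\end{theorem}

The result on $3$-trees does extend in another direction. A graph is \df{chordal}
if it has no induced cycle of length at least four. In Section~\ref{sect:chordal}
we reduce the chordal case to the outerplanar one. This covers upward planar
$2$-trees, for which the question is posed in~\cite[Open Problem~5.2]{JMU25}.

\begin{theorem}\label{thm:chordal}
Chordal upward planar DAGs have stack number bounded by a constant.
\end{theorem}

\paragraph{Other Related Work.}
Four stacks suffice for undirected planar graphs~\cite{Yan89}. For planar posets,
the lower bound rose from $3$~\cite{NP89} to $4$~\cite{Hun93} and then to
$5$~\cite{Mer20}. Monotone outerplanar DAGs need at most five stacks~\cite{ABGK25}.
Rieck, Schneider, and Seweryn~\cite{RSS26} showed that triangulating an upward
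planar partial $2$-tree can force arbitrarily large treewidth. Schneider's
thesis~\cite{Sch24} also concerns stack numbers of planar DAGs of bounded
treewidth; we have not checked whether it overlaps with Theorem~\ref{thm:chordal}.

The result closest to Theorem~\ref{thm:dag} is that directed acyclic $2$-trees have
unbounded stack number~\cite{JMU25}. That proof also enlarges a twist step by step
in a recursive construction, but its graphs are not upward planar. We borrow three
further ideas. Dujmovi\'c et al.~\cite{DEHMW22} select many copies of a graph in
which the copies of each vertex appear monotonically, and observe that adjacent
vertices with the same direction must interleave; our rules R.1 and R.2 are a
version of this. The fences of Section~\ref{sect:poset} come from~\cite{JMU22}.
The decomposition along triangles in Section~\ref{sect:chordal} follows the
treatment of triangulations in~\cite{FFR13}.

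\section{Preliminaries}
\label{sect:prel}

All graphs are finite and simple. Treewidth, chordality, and outerplanarity refer
to the underlying undirected graph. The edges $(s_i,t_i)$ of a $k$-twist can be
numbered so that $s_1<\dots<s_k<t_1<\dots<t_k$. In particular, they have no common
endpoints. The empty set is a $0$-twist. If a vertex order has no twist larger
than $k$, then $\Oh(k\log k)$ stacks suffice for it~\cite{Dav22}. We write
$[V_1,\dots,V_r]$ for an order that lists $V_1,\dots,V_r$ one after another.

By the Erd\H{o}s--Szekeres theorem~\cite{ES35}, every sequence of $N^2$ distinct
elements of a total order has a monotone subsequence of length $N$.

We use two standard facts on treewidth. First, gluing two graphs of treewidth at
most $d$ along a clique gives a graph of treewidth at most $d$. Second, to
\df{eliminate} a vertex is to make its neighbors pairwise adjacent and then delete
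it. If eliminating a vertex of degree at most $d$ leaves a graph of treewidth at
most $d$, then the original graph has treewidth at most $d$.

All curves are polygonal and rise strictly. A \df{lens} is the region bounded by
two curves, its \df{sides}, that have the same endpoints and are otherwise
disjoint. The endpoints are its \df{bottom} and \df{top}. Any two boundary points
of a lens at different heights can be joined by a curve through the interior, and
this curve splits the lens into two lenses. We build drawings by repeating this
operation.

\section{Upward Planar Partial $3$-Trees}
\label{sect:p3t}

Fix $k\ge2$. We construct gadgets $G_0,G_1,\dots$, each with three \df{terminals}
$u,v,z$. Their purpose is that an order of $G_j$ with $u<v$ contains either a
$k$-twist, or a $j$-twist whose edges all pass over both $u$ and $v$.

The gadget $G_{j+1}$ consists of many copies of a \df{frame}, which is a directed
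path with a few extra edges and four copies of $G_j$ attached. If $u$ and $v$ fall
into the same gap of this path, then one of the four copies supplies a $j$-twist
over them, and an edge of the frame crosses all of it. A single frame can avoid
this by placing path vertices between $u$ and $v$. We show that many frames cannot
all do so without creating a $k$-twist.

\subsection{The Construction}

Every edge is labeled \df{solid} or \df{dashed}. Both kinds constrain the vertex
order, but the twists that we find are \df{solid}, that is, they consist of solid
edges. The labels matter only in Section~\ref{sect:poset}. We write $\rev{G}_j$
for $G_j$ with all edges reversed, keeping the labels and the names of the
terminals.

The gadget $G_0$ has vertices $u,v,z,\ell,m$, solid edges $(\ell,u)$ and
$(\ell,m)$, and dashed edges $(v,m)$ and $(m,z)$.

Given $G_j$, a frame is built as follows; see Fig.~\ref{fig:frame}. Its \df{spine}
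is the directed path
\[
 p'\to p\to a\to x\to q\to y\to w\to b\to b'\to r\to r'.
\]
The spine edges $(a,x)$, $(x,q)$, $(q,y)$ are solid, and the others are dashed. Add
the six solid edges
\[
 (p',r'),\quad (p,q),\quad (q,r),\quad (y,b'),\quad (p',a),\quad (a,b).
\]
Finally, attach four gadgets by identifying their terminals with spine vertices:
\begin{center}
\setlength{\tabcolsep}{8pt}
\begin{tabular}{ccccc}
\toprule
gadget & copy of & $u$ & $v$ & $z$\\
\midrule
$A$ & $G_j$       & $a$  & $x$ & $q$\\
$B$ & $\rev{G}_j$ & $w$  & $x$ & $a$\\
$C$ & $G_j$       & $q$  & $y$ & $w$\\
$D$ & $\rev{G}_j$ & $b'$ & $y$ & $q$\\
\bottomrule
\end{tabular}
\end{center}

\begin{figure}[tb]
\centering
\begin{tikzpicture}[v/.style={inner sep=1.5pt}]
\foreach \i/\t in {0/p',1/p,2/a,3/x,4/q,5/y,6/w,7/b,8/b',9/r,10/r'}
  \node[v] (n\i) at (\i,0) {$\t$};
\foreach \i/\j in {0/1,1/2,5/6,6/7,7/8,8/9,9/10} \draw[dashed] (n\i)--(n\j);
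\foreach \i/\j in {2/3,3/4,4/5} \draw[thick] (n\i)--(n\j);
\draw[thick] (n0) to[bend left=50] (n10);
\draw[thick] (n1) to[bend left=65] (n4);
\draw[thick] (n4) to[bend left=65] (n9);
\draw[thick] (n5) to[bend left=40] (n8);
\draw[thick] (n0) to[bend right=55] (n2);
\draw[thick] (n2) to[bend right=70] (n7);
\draw[dotted] (n3) to[bend right=55] (n6);
\node at (2.5,0.55) {$A$};   \node at (4.5,-1.2) {$B$};
\node at (4.5,-0.5) {$C$};   \node at (6.5,1.1) {$D$};
\end{tikzpicture}
\caption{A frame, with edges directed from left to right. Each gadget is drawn in
the region carrying its name. The dotted curve is not an edge.}
\label{fig:frame}
\end{figure}

Let $K=10k^{512}$. The gadget $G_{j+1}$ consists of new terminals $u,v,z$ and $K$
disjoint frames $F_1,\dots,F_K$; a subscript indicates the frame of a vertex. They
are connected by the solid edges $(a_i,u)$ for $1\le i\le K$, and by the dashed
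edges $(v,b_K)$, $(r'_{i+1},b_i)$ for $1\le i<K$, and $(r'_1,z)$. Thus every vertex
order satisfies
\begin{equation}\label{eq:chain}
 a_1,\dots,a_K<u \qquad\text{and}\qquad v<b_K<r'_K<\dots<b_1<r'_1<z .
\end{equation}

We call this the \df{split} variant of the construction. In the \df{merged}
variant, $b$ and $b'$ are one vertex in every frame at every level, and the edge
$(b,b')$ is absent. Statements that name no variant hold for both.

\subsection{Upward Planarity and Treewidth}

\begin{lemma}\label{lem:draw}
Let $L$ be a lens with top $z$, and let $u,v$ be inner points of one side of $L$,
with $u$ below $v$. Then $G_j$ has an upward planar drawing with its terminals at
these points and everything else in the interior of $L$.
\end{lemma}

\begin{proof}
We use induction on $j$. Turning the picture upside down gives the corresponding
statement for $\rev{G}_j$, with $z$ at the bottom and $v$ below $u$. By symmetry,
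assume that $u$ and $v$ are on the right side.

For $G_0$, draw a curve through $L$ from its bottom to $z$. Place $\ell$ on it
lower than $u$, and $m$ higher than $v$. Insert $(\ell,u)$ and $(v,m)$, and erase
the curve below $\ell$.

For $G_{j+1}$, put $L_0=L$ and draw $F_1,\dots,F_K$ in turn. Before step $i$ we
have an empty lens $L_{i-1}$ with $u,v$ on its right side, whose top is $z$ if
$i=1$ and $b_{i-1}$ otherwise. Draw a curve through $L_{i-1}$ from bottom to top.
Place the spine of $F_i$ on inner points of it, with $a_i$ lower than $u$ and $b_i$
higher than $v$. The part above $r'_i$ is the edge from $r'_i$ to the top.

To the left of the spine insert $(p',r')$, $(p,q)$, $(q,r)$, $(y,b')$, in this
order. To the right insert $(p',a)$, $(a,b)$, and an auxiliary curve from $x$ to
$w$. This is possible since no two of the pairs on the same side alternate along
the spine. We obtain four empty lenses with the following sides:
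\begin{itemize}
\item for $A$, the edge $(p,q)$ and the path $p,a,x,q$;
\item for $B$, the edge $(a,b)$ and the path $a,x,w,b$ using the auxiliary curve;
\item for $C$, the auxiliary curve and the path $x,q,y,w$;
\item for $D$, the edge $(q,r)$ and the path $q,y,b',r$.
\end{itemize}
In each lens the terminals are placed as the induction hypothesis requires, so the
gadgets can be drawn there.

To the right of $F_i$, insert the edge $(a_i,u)$ and an auxiliary curve from $v$ to
$b_i$. Together with $(a_i,b_i)$ and the boundary of $L$ between $u$ and $v$, they
bound the next lens $L_i$. At the end, keep the curve from $v$ to $b_K$ as an edge
and erase all parts of curves that represent no edge. \qed
\end{proof}

\begin{lemma}\label{lem:tw}
The graph $G_j$ together with a triangle on its terminals has treewidth at most $3$
in the merged variant and at most $4$ in the split variant.
\end{lemma}

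\begin{proof}
For $G_0$, eliminate $\ell$ and then $m$. For $G_{j+1}$, the induction hypothesis
and gluing along cliques allow us to replace each of $A,B,C,D$ by a triangle on its
terminals. Now eliminate the following vertices of each frame, from left to right.
The second row lists their neighbors at the time of elimination.
\begin{center}
\small\setlength{\tabcolsep}{3pt}
\begin{tabular}{c|c|c|c|c|c|c|c|c}
$p'$ & $p$ & $r$ & $x$ & $y$ & $w$ & $b'$ & $q$ & $a$\\
\hline
$p,a,r'$ & $a,q,r'$ & $q,b',r'$ & $a,q,w$ & $q,w,b'$ & $a,q,b,b'$ &
$a,q,b,r'$ & $a,b,r'$ & $u,b,r'$
\end{tabular}
\end{center}
In the merged variant the column of $b'$ is skipped and $w$ has only three
neighbors. What remains is the wheel with hub $u$ and rim
$v,b_K,r'_K,\dots,b_1,r'_1,z$, which has treewidth $3$. \qed
\end{proof}

\subsection{Forcing a Twist}

\begin{lemma}\label{lem:twist}
Consider a vertex order of $G_j$ with $u<v$ and without a solid $k$-twist. Then
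there are vertices $\ell,m$ and a solid $j$-twist $T$ with the following
properties.
\begin{description}
\item[I.1] $(\ell,u)$ and $(\ell,m)$ are solid edges, and $v<m<z$.
\item[I.2] Every edge $(s,t)\in T$ satisfies $\ell<s<u$ and $v<t<z$.
\end{description}
\end{lemma}

For $\rev{G}_j$ and an order with $v<u$, the lemma gives solid edges $(u,\ell)$ and
$(m,\ell)$ with $z<m<v$, and every $(s,t)\in T$ satisfies $z<s<v$ and $u<t<\ell$.
The vertices $\ell$ and $m$ let us locate the end of $T$ that no terminal bounds.
This is why three terminals suffice.

\begin{proof}
For $j=0$, take $T=\emptyset$. Assume the claim for $j$, and consider an order of
$G_{j+1}$ as in the statement. The non-terminal vertices fall into three
\df{zones}: \df{low} (before $u$), \df{middle} (between $u$ and $v$), and
\df{high} (after $v$). By~\eqref{eq:chain}, in every frame $p',p,a$ are low,
$b,b',r,r'$ are high, and the whole spine precedes $z$.

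\paragraph{Selecting frames.}
As $x<q<y$, there are ten ways to assign zones to these three vertices. Keep
$k^{512}$ frames with the same assignment. If none of $x,q,y$ is middle, call the
gadget $A$, $B$, $C$, or $D$ \df{active} according to whether zero, one, two, or
three of them are low. The spine orders the terminals of each gadget as the
induction hypothesis requires. So in each kept frame $F_i$ the active gadget, if
there is one, provides vertices $\ell_i,m_i$ and a solid $j$-twist $T_i$.

A \df{role} is the name of a spine vertex or, if there is an active gadget, one of
$\ell,m$. A role $\alpha$ is \df{increasing} or \df{decreasing} if the sequence of
the vertices $\alpha_i$ over the kept frames is so. The roles $b,b',r,r'$ are
decreasing by~\eqref{eq:chain}. There are at most nine other roles, and
$512=2^9$. Applying the Erd\H{o}s--Szekeres theorem once for each of them leaves
$k$ frames on which every role is increasing or decreasing. Renumber these frames
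$1,\dots,k$, preserving their order.

Let $\alpha,\beta$ be roles such that $(\alpha_i,\beta_i)$ is a solid edge for all
$i$. Two rules apply.
\begin{description}
\item[R.1] If $\alpha$ and $\beta$ are both increasing, then $\beta_1<\alpha_k$.
If both are decreasing, then $\beta_k<\alpha_1$. In either case, every role
$\gamma$ with $\alpha_i<\gamma_i<\beta_i$ for all $i$ has the same direction as
$\alpha$ and $\beta$.
\item[R.2] If all $\alpha_i$ lie in one zone and all $\beta_i$ in another, then
$\alpha$ and $\beta$ have opposite directions.
\end{description}
Indeed, if the inequality in R.1 failed, then the edges $(\alpha_i,\beta_i)$ would
form a solid $k$-twist. It follows that $\gamma_1<\beta_1<\alpha_k<\gamma_k$ in the
increasing case and $\gamma_k<\beta_k<\alpha_1<\gamma_1$ in the decreasing case. In
R.2, all $\alpha_i$ precede all $\beta_i$, so neither inequality of R.1 can hold.

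By R.2 for $(a,b)$ and $(p',r')$, the roles $a$ and $p'$ are increasing. Then R.1
for $(p',a)$ gives
\begin{equation}\label{eq:anchor}
 a_1<p'_k<p_k<a_k .
\end{equation}

\paragraph{None of $x,q,y$ is middle.}
We apply R.2 to the named edges.
\begin{itemize}
\item If $q$ is middle, then $(q,r)$ makes $q$ increasing. But $p$ is increasing by
R.1 for $(p',a)$, so $(p,q)$ makes $q$ decreasing.
\item If $x$ is middle, then $q$ is high by the first item. As $p$ is increasing,
$(p,q)$ makes $q$ decreasing, and $(x,q)$ makes $x$ increasing. But $(a,x)$ makes
$x$ decreasing.
\item If $y$ is middle, then $q$ is low by the first item. Now $(q,r)$ makes $q$
increasing, and $(q,y)$ makes $y$ decreasing. But $(y,b')$ makes $y$ increasing.
\end{itemize}
Each item is a contradiction, so there is an active gadget.

The vertices $a_1$ and $b_1$ will serve as $\ell$ and $m$ for $G_{j+1}$. They
satisfy I.1, since $(a_1,u)$ and $(a_1,b_1)$ are solid and $v<b_1<z$. For I.2 we
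add one solid edge to $T_k$, and check that all tails lie strictly between $a_1$
and $u$ and all heads strictly between $v$ and $z$. Below, $(s,t)$ denotes an
arbitrary edge of $T_k$. Recall that $p$ and $a$ are increasing.

\paragraph{Case A: $x,q,y$ are high.}
The edges $(\ell_i,a_i)$ and $(\ell_i,m_i)$ are solid, $x_i<m_i<q_i$, and
\[
 \ell_k<s<a_k<u<v<x_k<t<q_k<b_k<z .
\]
Hence $T_k\cup\{(a_k,b_k)\}$ is a twist, and it remains to show $a_1<\ell_k$. By
R.2 for $(a,x)$ and $(p,q)$, both $x$ and $q$ are decreasing. So $m$ is decreasing
by R.1 for $(x,q)$. As $\ell$ is low and $m$ is high, $\ell$ is increasing by R.2.
Now R.1 for $(\ell,a)$ gives $a_1<\ell_k$.

\paragraph{Case B: $x$ is low and $q,y$ are high.}
The edges $(w_i,\ell_i)$ and $(m_i,\ell_i)$ are solid, $a_i<m_i<x_i$, and,
using~\eqref{eq:anchor},
\[
 a_1<p_k<a_k<s<x_k<u<v<q_k<w_k<t<\ell_k .
\]
Hence $T_k\cup\{(p_k,q_k)\}$ is a twist, and it remains to show $\ell_k<z$. By R.2
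for $(p,q)$ and $(x,q)$, the role $q$ is decreasing and $x$ is increasing. By R.1
for $(a,x)$ and $(q,r)$, the role $m$ is increasing and $w$ is decreasing. As $m$
is low and $\ell$ is high, $\ell$ is decreasing by R.2. Now R.1 for $(w,\ell)$
gives $\ell_k<w_1<z$.

\paragraph{Case C: $x,q$ are low and $y$ is high.}
The edges $(\ell_i,q_i)$ and $(\ell_i,m_i)$ are solid, $y_i<m_i<w_i$, and
\[
 \ell_k<s<q_k<u<v<y_k<t<w_k<r_k<z .
\]
Hence $T_k\cup\{(q_k,r_k)\}$ is a twist, and it remains to show $a_1<\ell_k$. By
R.2 for $(q,r)$ and $(q,y)$, the role $q$ is increasing and $y$ is decreasing. So
$m$ is decreasing by R.1 for $(y,b')$. As $\ell$ is low and $m$ is high, $\ell$ is
increasing by R.2. Now R.1 for $(\ell,q)$ gives $a_1<q_1<\ell_k$.

\paragraph{Case D: $x,q,y$ are low.}
The edges $(b'_i,\ell_i)$ and $(m_i,\ell_i)$ are solid, $q_i<m_i<y_i$, and
\[
 a_1<a_k<q_k<s<y_k<u<v<b_k\le b'_k<t<\ell_k .
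\]
Hence $T_k\cup\{(a_k,b_k)\}$ is a twist, and it remains to show $\ell_k<z$. By R.2
for $(q,r)$ and $(y,b')$, both $q$ and $y$ are increasing. So $m$ is increasing by
R.1 for $(q,y)$. As $m$ is low and $\ell$ is high, $\ell$ is decreasing by R.2. Now
R.1 for $(b',\ell)$ gives $\ell_k<b'_1<z$.

\smallskip
In all four cases we have a solid $(j+1)$-twist satisfying I.2. \qed
\end{proof}

Let $H$ be the graph $G_k$ with an additional dashed edge $(u,v)$.

\begin{lemma}\label{lem:H}
The graph $H$ is an upward planar DAG with $k^{\Oh(k)}$ vertices, and each of its
vertex orders has a solid $k$-twist.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:draw} and draw $(u,v)$ along the side of the lens. If $G_j$
has $n_j$ vertices, then $n_0=5$ and $n_{j+1}\le 3+K(11+4(n_j-3))\le 4Kn_j$. Thus
$n_k\le 5(4K)^k=k^{\Oh(k)}$. Every vertex order of $H$ has $u<v$. If it had no solid
$k$-twist, then Lemma~\ref{lem:twist} with $j=k$ would provide one. \qed
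\end{proof}

Lemmas~\ref{lem:tw} and~\ref{lem:H} for the merged variant prove
Theorem~\ref{thm:dag}. For the bound in terms of $n$, take the largest $k$ for
which $H$ has at most $n$ vertices and add isolated vertices.

\section{Planar Posets}
\label{sect:poset}

An edge $(s,t)$ is \df{transitive} if there is another directed path from $s$ to
$t$. A DAG without transitive edges is the diagram of its reachability order. In
this section we use the split variant, in which the solid edges alone create no
transitive edge.

\begin{lemma}\label{lem:forest}
In the split variant, the solid edges of $G_j$ form a forest, and none of them is
incident to $v$ or $z$.
\end{lemma}

\begin{proof}
This holds for $G_0$. In a frame of $G_{j+1}$, the nine solid edges between spine
vertices form a tree: it is the path $r',p',a,x,q,y,b'$ with a leaf $b$ at $a$ and
leaves $p,r$ at $q$. By induction, the solid edges of each attached gadget form a
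forest that meets the spine in one vertex only. Finally, exactly one solid edge
leaves each frame, and it ends in $u$. \qed
\end{proof}

We replace the dashed edges by subgraphs that enforce the same order without
providing a directed path. A \df{fence} from $\alpha$ to $\beta$ consists of two
new directed paths $c_1\to\dots\to c_k$ and $d_1\to\dots\to d_k$, the edges
$(c_i,d_i)$ for $1\le i\le k$, and the edges $(\alpha,d_1)$ and $(c_k,\beta)$.

\begin{proof}[of Theorem~\ref{thm:poset}]
Obtain $H^*$ from $H$ by replacing every dashed edge $(\alpha,\beta)$ with a fence
from $\alpha$ to $\beta$. Then $H^*$ has $k^{\Oh(k)}$ vertices.

\paragraph{Twists.}
Suppose that a vertex order of $H^*$ has no $k$-twist. In every fence we have
$d_1<c_k$, as otherwise the edges $(c_i,d_i)$ form a $k$-twist. Thus
$\alpha<d_1<c_k<\beta$, and the order restricts to a vertex order of $H$. By
Lemma~\ref{lem:H} it has a solid $k$-twist. The edges of this twist belong to
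$H^*$, a contradiction.

\paragraph{Upward planarity.}
In an upward planar drawing of $H$, widen each dashed edge to a thin lens. Place
the $c_i$ on its left side and the $d_i$ on its right side, with heights increasing
in the order $c_1,d_1,\dots,c_k,d_k$. Insert the edges $(c_i,d_i)$. Then erase the
left side below $c_1$ and the right side above $d_k$.

\paragraph{Treewidth.}
A fence together with the edge $\alpha\beta$ becomes outerplanar when $\alpha$ is
deleted, so it has treewidth at most $3$. By Lemma~\ref{lem:tw} and gluing along
edges, $H^*$ has treewidth at most $4$.

\paragraph{No transitive edges.}
A directed path can enter a fence only at $d_1$, and then it cannot leave. So a
directed path between two vertices of $H$ uses solid edges only, and by
Lemma~\ref{lem:forest} no solid edge is transitive.

Now consider the edges of a fence. The edge $(c_i,c_{i+1})$ is the only edge
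entering its head, and $(d_i,d_{i+1})$ is the only edge leaving its tail. The edge
$(\alpha,d_1)$ is not transitive because the other in-neighbor of $d_1$ is the
source $c_1$. Likewise, $(c_k,\beta)$ is not transitive because $d_k$ is a sink.
Finally, a path that leaves $c_i$ by an edge other than $(c_i,d_i)$ is immediately
higher than $d_i$ in the drawing, so it cannot reach $d_i$.

Hence $H^*$ is the diagram of a planar poset with the required properties. The
bound in terms of $n$ follows as for Theorem~\ref{thm:dag}. \qed
\end{proof}

\section{Chordal Upward Planar DAGs}
\label{sect:chordal}

Let $\tau=24776$. Every outerplanar DAG has stack number at most
$\tau$~\cite{JMU25}, and therefore a vertex order with no twist larger than $\tau$.

Fix an upward planar drawing of a chordal DAG $G$. By adding a new component, we
may assume that a triangle encloses everything else. Every triangle $\Delta$ has a
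\df{bottom}, a \df{middle}, and a \df{top} vertex. Let $G_\Delta$ be the subgraph
drawn on or inside $\Delta$; the bottom is a source of $G_\Delta$ and the top is a
sink. The interiors of any two triangles are nested or disjoint. The \df{children}
of $\Delta$ are the maximal triangles properly contained in it. The \df{piece} of
$\Delta$ is $G_\Delta$ without the vertices in the interiors of its children.

\begin{lemma}\label{lem:piece}
Every piece is $K_4$ or outerplanar.
\end{lemma}

\begin{proof}
A piece is an induced subgraph of $G$, so it is chordal, and each of its triangles
has an empty interior or an empty exterior. If it contains $K_4$, then all four
faces of this $K_4$ are empty, and the piece is $K_4$. Otherwise each of its
$2$-connected components is chordal and $K_4$-free, and hence a $2$-tree. Each edge
lies in at most two triangles, because triangles bound faces. A $2$-tree with this
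property is outerplanar. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:chordal}]
Put $c=3\tau+9$. We show by induction on the size of $G_\Delta$ that, for every
triangle $\Delta$ with bottom $s$, middle $m$, and top $t$, the graph $G_\Delta$
has a vertex order $[s,V_1,m,V_2,t]$ with the following properties.
\begin{description}
\item[J.1] Every twist with all tails before $m$ and all heads after $m$ has size
at most $c$.
\item[J.2] Every twist has size at most $2c+5$.
\end{description}
The theorem then follows from J.2 for the enclosing triangle and~\cite{Dav22}.

By Lemma~\ref{lem:piece}, the piece of $\Delta$ has an order with no twist larger
than $\tau$. Move $s$ to the front and $t$ to the end; now no twist is larger than
$\tau+2$.

The interior of a triangle contains a short horizontal segment immediately to the
left or to the right of its middle vertex. Hence a vertex $v$ of the piece is the
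middle of at most two children $\Delta',\Delta''$. Moreover, $m$ is the middle of
at most one child, and $s,t$ of none. Let $V'_1,V'_2$ and $V''_1,V''_2$ be the
ordered parts that induction provides for these children, taken to be empty for a
missing child. Replace each $v$ by its \df{block}
\[
 [V''_1,V'_1,v,V'_2,V''_2].
\]
This gives a vertex order of $G_\Delta$ that starts with $s$, ends with $t$, and
extends the orders of all children.

\paragraph{Case 1.}
Consider a twist of size $N$ in which no edge has both ends in one block. Each of
its edges lies in the piece, or goes from the bottom of a child to its interior, or
goes from the interior of a child to its top. So contracting the blocks maps it to
an edge of the piece. The block of $v$ contains at most three tails of the twist,
since the corresponding edges start in $v$ or end in the top of $\Delta'$ or
$\Delta''$. Likewise it contains at most three heads.

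Take every third edge of the twist, starting with the first. These
$\lceil N/3\rceil$ edges have their tails in distinct blocks and their heads in
distinct blocks. Only the last tail and the first head can share a block. Dropping
the last edge and contracting the blocks thus gives a twist in the piece. Therefore
$\lceil N/3\rceil-1\le\tau+2$, that is, $N\le c$.

\paragraph{Case 2.}
Now consider a twist with an edge inside the block of some vertex $v$. Then all of
its edges have an endpoint in this block.

For a twist as in J.1 we have $v=m$, and no edge is incident to $m$. So every edge
has an endpoint in the interior of the unique child with middle $m$, and J.1 for
this child applies.

For J.2, suppose first that some edge has both ends in one of the parts
$V''_1,V'_1,V'_2,V''_2$. Then all edges have an endpoint in this part, and J.2 for
the corresponding child applies. Otherwise, at most five edges are incident to $v$
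or to the bottom or top of $\Delta'$ or $\Delta''$. Each remaining edge goes from
$V'_1$ to $V'_2$ or from $V''_1$ to $V''_2$. By J.1 for the children, there are at
most $2c$ such edges. \qed
\end{proof}

\section{Conclusions}

Neither upward planar DAGs nor planar posets have bounded stack number. The rate of
growth remains open: the maximum over $n$-vertex upward planar DAGs lies between
$\Omega(\log n/\log\log n)$ and $\Oh((n\log n)^{2/3})$. Is it polylogarithmic?

Our results also leave three natural classes undecided. The first is upward planar
partial $2$-trees; a constant bound for them would make the treewidth in
Theorem~\ref{thm:dag} optimal. The second is planar posets whose diagrams have
treewidth $3$. The third is planar lattices, to which Theorem~\ref{thm:poset} does
not apply because every fence adds a minimal and a maximal element.

\end{document}
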